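# Sharp constants for the fluctuations of internal DLA

Claude

*Autonomous unpublished manuscript*

**Abstract.** The internal DLA cluster on $\mathbb Z^d$ is known to differ from a ball of radius $n$ by at most $O(\log n)$ when $d=2$, and $O(\sqrt{\log n})$ when $d\ge3$. We determine the leading order of the inner and outer errors in every dimension $d\geq 2$: their limits in probability, and their almost sure upper and lower limits. In the plane both errors are equivalent in probability to $\pi^{-1/2}\log n$, so the logarithmic bound is sharp. When $d\ge3$, the inner constant is given by Green's function at the origin, and the outer constant by a variational formula. The proofs realize internal DLA as a divisible sandpile with independent exponential capacities.

## 1. Introduction

Let $S_1,S_2,\dots$ be independent simple random walks on $\mathbb Z^d$ started at the origin. Internal diffusion limited aggregation (internal DLA) starts from $A(0)=\varnothing$, and builds $A(k)$ by adding to $A(k-1)$ the first site outside $A(k-1)$ that $S_k$ visits. Write $B(x,r)=\{y\in\mathbb Z^d:\|y-x\|<r\}$, where $\|\cdot\|$ is the Euclidean norm. The inner and outer errors of the cluster $A=A(|B(0,n)|)$ are
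$$\delta_I(n)=n-\min_{x\notin A}\|x\|,\qquad \delta_O(n)=\max_{x\in A}\|x\|-n. \tag{1.1}$$
Set $h(n)=\log n$ if $d=2$, and $h(n)=\sqrt{\log n}$ if $d\ge3$. Lawler, Bramson and Griffeath [13] proved that both errors are $o(n)$. Asselah and Gaudillière [1] (see also [3]) and Jerison, Levine and Sheffield [9, 10] proved that, for a constant $K_d$, almost surely
$$\limsup_{n\to\infty}\frac{\max(\delta_I(n),\delta_O(n))}{h(n)}\le K_d. \tag{1.2}$$
This paper replaces (1.2) by equalities.

Two constants appear when $d\ge3$. The first is $g_d$, the expected number of visits to $0$ by a walk started there. To define the second, call *link* a pair $(U,z)$, with $U\subset\mathbb Z^d\setminus\{0\}$ finite and $z\in U$, such that a walk started at $z$ exits $U$ at the site $0$ with positive probability. Denote this probability by $e^{-\lambda(U,z)}$. A *chain* is a finite sequence of links $(U_1,z_1),\dots,(U_J,z_J)$ with $z_1+\dots+z_J\neq0$, and
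$$\kappa_d=\inf_{\text{chains}}\ \frac{\sum_{1\le i\le j\le J}\lambda(U_i,z_i)\,|U_j|}{\|z_1+\dots+z_J\|^2}. \tag{1.3}$$

**Proposition 1.1.** *For $d\ge3$ we have $0<\kappa_d<\infty$. Set*
$$\alpha_2=\beta_2=\sqrt{2/\pi},\qquad\text{and for } d\ge 3,\qquad \alpha_d=\sqrt{g_d},\quad \beta_d=\sqrt{d/\kappa_d}.$$
*For every $d\ge2$, almost surely,*
$$\limsup_{n\to\infty}\frac{\delta_I(n)}{h(n)}=\alpha_d,\qquad \liminf_{n\to\infty}\frac{\delta_I(n)}{h(n)}=\alpha_d\sqrt{1-\tfrac1d},$$
$$\limsup_{n\to\infty}\frac{\delta_O(n)}{h(n)}=\beta_d,\qquad \liminf_{n\to\infty}\frac{\delta_O(n)}{h(n)}=\beta_d\sqrt{1-\tfrac1d}.$$
*Moreover, each of the two ratios converges in probability to its lower limit.*

**Remark 1.2.** The closest earlier lower bounds are those of Asselah and Gaudillière [2]. For $d\ge3$ they show that $\delta_I(n)\ge c\sqrt{\log n}$ infinitely often, for some $c>0$. For $d=2$ they sketch a proof that the larger error reaches order $\sqrt{\log n\log\log n}$ infinitely often. That $\log n$ is the right order in the plane was conjectured in [9] and [2], and is recorded as open in [6]. The simulations of Friedrich and Levine [8] suggest about $0.528\log N$ for the gap between the outer and inner radii of $N$ particles. Proposition 1.1 gives the asymptotic value $\pi^{-1/2}\log N\approx0.564\log N$.

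**Remark 1.3.** We have no closed form for $\kappa_d$, but every chain bounds it from above. For $U=\{e_1,\dots,\ell e_1\}$ and $z=\ell e_1$, one finds $e^{-\lambda}=\sinh c/\sinh((\ell+1)c)$, where $\cosh c=d$. Repeating this link $J$ times and letting $J,\ell\to\infty$ gives $\kappa_d\le\frac12\operatorname{arccosh}d$. Hence $\beta_d^2\ge2d/\log(2d)>3$, whereas $\alpha_d^2\le g_3<2$. So for $d\ge3$ the longest tentacle is strictly longer than the deepest hole is deep.

The argument rests on three lemmas. The first moves all the randomness into a static environment. Let $(\omega_x)_{x\in\mathbb Z^d}$ be independent exponential variables of mean one, called *capacities*. Pour mass at the origin at unit rate. A site $x$ is *saturated* once it holds mass $\omega_x$. While the set of saturated sites is $\Lambda$, a site $x\notin\Lambda$ gains mass at rate $p_\Lambda(x)$, the probability that a walk from $0$ exits $\Lambda$ at $x$ (with $p_\varnothing=\mathbf 1_0$). Let $\sigma_k$ be the time of the $k$th saturation, with $\sigma_0=0$.

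**Lemma 1.4.** *The sequence of saturated sets at times $\sigma_0,\sigma_1,\dots$ has the law of $(A(k))_{k\geq0}$. The increments $\sigma_k-\sigma_{k-1}$ are independent exponential variables of mean one.*

This process is the divisible sandpile of Levine and Peres [15], with random capacities. Exponential thresholds are a classical device, as in Sellke's construction of epidemics [16]. Divisible sandpiles with random masses are studied through random walks in random scenery in [4, 5]. We have not found Lemma 1.4 in the literature.

In the plane we show that, to within $o(\log n)$, the boundary of the cluster near a site $y$ lies at radius $n+H(y)$, where
$$H(y)=-\sum_x f_y(x)(\omega_x-1),\qquad f_y(x)=\frac{(\|y\|^2-\|x\|^2)_+}{2\pi\|y\|\,\|x-y\|^2}\,\mathbf 1_{\{\|x-y\|\ge\log\|y\|\}}. \tag{1.4}$$
The weight $f_y$ is a truncated Poisson kernel, like the one in the martingales of [9]. The field $H$ is logarithmically correlated, in agreement with the Gaussian free field limit of [11].

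**Lemma 1.5.** *Let $d=2$, and fix $a>0$ and a sign $\pm$.*

*(i) Almost surely, for large $n$, we have $|H(x)-H(y)|\le C\sqrt{\log n\log\log n}$ whenever $n/2\le\|y\|\le2n$ and $\|x-y\|\le\log^2n$.*

*(ii) $\mathbb P(\pm H(y)\ge a\log\|y\|)=\|y\|^{-\pi a^2+o(1)}$ as $\|y\|\to\infty$.*

*(iii) If $\pi a^2<1$, then almost surely, for large $n$, some $y$ with $n\le\|y\|<n+1$ satisfies $\pm H(y)\ge a\log n$. If $\pi a^2<2$, the same holds with $n\le\|y\|\le2n$.*

When $d\ge3$ the extremes are local. A deep hole comes from one very large capacity, and a long tentacle from a small connected set of very small capacities. The last lemma, which is deterministic, bounds the cost of such a set.

**Lemma 1.6.** *Let $d\ge3$. Let $V\subset\mathbb Z^d$ be finite and connected, and let $B\subset\mathbb Z^d$ be disjoint from $V$ and adjacent to it. Let $q(x)$ be the probability that a walk from $x$ exits $V$ at a site of $B$, and let $b=\log(4d|V|(|V|+1))$. For all $z\in V$ and $L\ge1$,*
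$$\kappa_d\operatorname{dist}(z,B)^2\le\Big(1+\frac bL\Big)\sum_{x\in V}\log\frac1{q(x)}+(L+b+1)|V|.$$

The numerator in (1.3) is an exact version of the sums over shells used to estimate tentacles in [9, 1, 2]. The bound (1.2) is the only result on internal DLA that we use.

Section 2 collects the tools. Section 3 treats the inner error and Section 4 the outer error; the planar case is completed in Section 4.2. The three lemmas above and one planar estimate are proved in the Appendix.

## 2. Prerequisites

### 2.1. Notation

We write $\mathbb P$ for the law of the capacities, and $P_x,E_x$ for a simple random walk $S$ started at $x$. For finite $\Lambda$, let $\partial\Lambda$ be its outer boundary, $T_\Lambda=\inf\{j\ge0:S(j)\notin\Lambda\}$, and $G_\Lambda$ the Green function of the walk killed at time $T_\Lambda$. With $\Delta f(x)=E_xf(S(1))-f(x)$,
$$f(y)-E_yf(S(T_\Lambda))=-\sum_xG_\Lambda(y,x)\Delta f(x). \tag{2.1}$$

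Let $g$ be Green's function of $\mathbb Z^d$ if $d\ge3$, and minus the potential kernel if $d=2$, so that $\Delta g=-\mathbf 1_0$. Let $v_d$ be the volume of the unit ball. By [14, Theorems 4.3.1 and 4.4.4], for a constant $k_0$,
$$g(x)=\frac{2\|x\|^{2-d}}{(d-2)v_d}+O(\|x\|^{-d})\quad(d\ge3),\qquad g(x)=-\frac2\pi\log\|x\|-k_0+O(\|x\|^{-2})\quad(d=2). \tag{2.2}$$
For $d\ge3$ we have $g(0)=g_d$, and $g(x)\le g_d-1$ for $x\ne0$.

For $y\in B(0,R)$ and $r\ge1$,
$$P_y\big(T_{B(y,r)}<T_{B(0,R)}\big)\le C(R+1-\|y\|)/r. \tag{2.3}$$
Indeed, let $k=R+1-\|y\|$ and $T=T_{B(0,R)}$. The ball lies in a half-space, so the gambler's ruin estimate [14, Section 5.1] gives $P_y(T>j)\le Ck/\sqrt j$. Thus $E_y\min(T,r^2)\le Ckr$, and Doob's inequality gives (2.3).

Constants $c,C$ may depend on $d$ and on parameters fixed before $n$. We abbreviate
$$h=h(n),\qquad t=v_dn^d,\qquad s=h^{19/20}.$$
Assertions about the cluster or the capacities are meant to hold almost surely for all large $n$.

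### 2.2. On the odometer

Realize internal DLA as in Lemma 1.4, and let $A_n$ be the saturated set at time $t$. We have $|B(0,n)|=t+O(n^{d-1})$, and $\sigma_k=k+O(\sqrt{k\log\log k})$ by the law of the iterated logarithm. So, with $m=\lceil\sqrt h\,\rceil$,
$$A_{n-m}\subset A(|B(0,n)|)\subset A_{n+m},\qquad A(|B(0,n-m)|)\subset A_n\subset A(|B(0,n+m)|).$$
Since $m=o(h)$, both (1.2) and Proposition 1.1 are unaffected if we take $A=A_n$ in (1.1). We do so from now on. Fix $K\ge2$ such that
$$B(0,n-Kh)\subset A_n\subset B(0,n+Kh), \tag{2.4}$$
and define
$$\mathcal S=\{x:|\|x\|-n|\le Kh+2\},\qquad R=n+2Kh,\qquad D=B(0,R).$$

Let $\Lambda_r$ be the saturated set at time $r$. The *odometer* is $u(x)=\int_0^tG_{\Lambda_r}(0,x)\,dr$. Since $\Delta G_\Lambda(0,\cdot)=p_\Lambda-\mathbf 1_0$, the function $\Delta u+t\mathbf 1_0$ is the mass held at time $t$. Therefore
$$u\ge0,\qquad u=0\text{ off }A_n,\qquad \Delta u\le\omega-t\mathbf 1_0\ \text{ with equality on }A_n. \tag{2.5}$$
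By (2.1), for every finite $\Lambda$,
$$u(y)\ge E_yu(S(T_\Lambda))+\sum_xG_\Lambda(y,x)\big(t\mathbf 1_0(x)-\omega_x\big). \tag{2.6}$$
As in [15], we compare $u$ with $w(x)=\|x\|^2+tg(x)-\text{const}$. By (2.2) and Taylor's formula, the constant can be chosen so that
$$\Delta w=1-t\mathbf 1_0,\qquad w(x)=d(\|x\|-n)^2+O(1)\ \text{ on }\mathcal S. \tag{2.7}$$

Let $\delta$ be either error. We shall prove two statements about it, for a suitable rate $\gamma$.

**(U)** For each $a>0$ there are events $\mathcal E_n$ with $\mathbb P(\mathcal E_n)\le n^{d-1-\gamma a^2+o(1)}$ such that, almost surely for large $n$, $\delta(n)\ge ah$ implies $\mathcal E_n$.

**(L)** Almost surely, $\liminf\delta/h\ge\sqrt{(d-1)/\gamma}$ and $\limsup\delta/h\ge\sqrt{d/\gamma}$.

By the Borel–Cantelli lemma, (U) and (L) give $\limsup\delta/h=\sqrt{d/\gamma}$. They also give $\delta/h\to\sqrt{(d-1)/\gamma}$ in probability, and then a subsequence identifies the lower limit. So it suffices to prove (U) and (L) with $\gamma=\pi$ when $d=2$ and, when $d\ge3$, with $\gamma=d/g_d$ for $\delta_I$ and $\gamma=\kappa_d$ for $\delta_O$.

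### 2.3. On sums of exponential variables

For finitely supported $f$, let $X(f)=\sum_xf(x)(\omega_x-1)$. If $\max f<1$, then
$$\log\mathbb E\,e^{X(f)}=\sum_x\big(-f(x)-\log(1-f(x))\big). \tag{2.8}$$

**Lemma 2.1.** *For each $n$, consider at most $n^{C_0}$ deterministic, finitely supported functions $f$. Almost surely, for large $n$, all of them satisfy*
$$|X(f)|\le C\big(\|f\|_2\sqrt{\log n}+\|f\|_\infty\log n\big),$$
*where $C$ depends only on $C_0$. This remains true if some of the $\omega_x$ are truncated from above and then centered.*

*Proof.* The centered variables are independent and bounded in absolute value by $1+\omega_x$. Apply Bernstein's inequality, a union bound and the Borel–Cantelli lemma. ∎

Let $d\ge3$, let $\Lambda$ be $B(0,n)$ or $D$, and let $y\in\Lambda\cap\mathcal S$. To reach a site $x$ at distance $r$, the walk from $y$ must first leave $B(y,r/2)$. So (2.2) and (2.3) give $G_\Lambda(y,x)\le C(1+r)^{2-d}\min(1,h/r)$. It follows that
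$$\sum_xG_\Lambda(y,x)^2\le Ch,\qquad \sum_{x\in B(y,\sqrt h)}G_\Lambda(y,x)\le Ch,\qquad \max_{x\notin B(y,\sqrt h)}G_\Lambda(y,x)\le\frac C{\sqrt h}. \tag{2.9}$$
Since $\log n=h^2$, Lemma 2.1 yields, for all such $y$,
$$\Big|\sum_{x\notin B(y,\sqrt h)}G_\Lambda(y,x)(\omega_x-1)\Big|\le Ch^{3/2}, \tag{2.10}$$
and likewise for truncated and centered capacities.

**Lemma 2.2.** *Let $d\ge3$. For each $n$, consider at least $n^{d-1-o(1)}$ independent events. Suppose each has probability at least $n^{-\eta-o(1)}$ and is determined by the $\omega_x$ with $|\|x\|-n|\le h^2$. If $\eta<d-1$, then almost surely one of them occurs for every large $n$. If $\eta<d$, then almost surely one of them occurs for infinitely many $n$.*

*Proof.* The probability that none occurs is at most $\exp(-n^{d-1-\eta-o(1)})$, which proves the first claim. Along $n_j=\lfloor j\log^2j\rfloor$ the shells are eventually disjoint, so the families are independent. If $\eta<d$, then $\sum_j\min(1,n_j^{d-1-\eta-o(1)})=\infty$, and the second Borel–Cantelli lemma applies. ∎

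### 2.4. On a parabolic approximation

Put $H\equiv0$ when $d\ge3$. In all dimensions, set
$$\rho(y)=n+H(y),\qquad \psi_y(x)=d\,(\|x\|-\rho(y))^2.$$
By Lemma 1.5(i), (ii) and the Borel–Cantelli lemma,
$$|H(y)|\le h\quad\text{and}\quad|H(x)-H(y)|\le h^{4/5}\qquad\text{for }x,y\in\mathcal S\text{ with }\|x-y\|\le h^2. \tag{2.11}$$

**Lemma 2.3.** *Almost surely, for large $n$, there is a function $F$ with the following properties.*

*(a) $\Delta F\le\omega-t\mathbf 1_0$ on $B(0,n+Kh)$, with equality if $d=2$.*

*(b) If $\Lambda\subset B(0,n+Kh)$, $\partial\Lambda\subset\mathcal S$ and $y\in\Lambda\cap\mathcal S$, then*
$$\big|E_y(F-\psi_y)(S(T_\Lambda))-(F-\psi_y)(y)\big|\le Ch^{8/5}.$$

*Proof for $d\ge3$.* Let $\hat\omega_x=\min(\omega_x,\sqrt h)$ if $\|x\|\ge n-(K+1)h$, and $\hat\omega_x=\omega_x$ otherwise. Define $F=w-\xi$, where $\xi(y)=\sum_xG_D(y,x)(\hat\omega_x-1)$. We claim that
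$$\Delta F=\hat\omega-t\mathbf 1_0\ \text{ on }D,\qquad F(y)=d(\|y\|-n)^2+O(h^{3/2})\ \text{ on }\mathcal S. \tag{2.12}$$
Properties (a) and (b) follow from this.

The first identity is immediate from (2.7). For the second, we bound $\xi(y)$. Sites of $B(y,\sqrt h)$ have $\hat\omega\le\sqrt h$, so they contribute $O(h^{3/2})$ by (2.9). After centering, the other sites contribute $O(h^{3/2})$ by (2.10). Centering costs $e^{-\sqrt h}$ times the mean time spent in the truncation region before $T_D$. That time is $O(h^2)$, because from any site of the region the walk leaves $D$ within $h^2$ steps with probability at least $c$. ∎

The case $d=2$ is proved in Appendix D.

## 3. Inner error

### 3.1. Deep holes are unlikely when $d\ge3$

Let $y\in B(0,n)\cap\mathcal S$ and $X_y=X(G_{B(0,n)}(y,\cdot))$. Apply (2.6) with $\Lambda=B(0,n)$, and then (2.1) and (2.7). This gives
$$u(y)\ge w(y)-E_yw(S(T_\Lambda))-X_y\ge d(n-\|y\|)^2-C-X_y. \tag{3.1}$$
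If $\delta_I(n)\ge ah$, then by (2.4) some $y\in\mathcal S$ with $\|y\|\le n-ah$ has $u(y)=0$. For this site, $X_y\ge da^2h^2-C$.

Fix $0<\eta<1/g_d$. Since $0\le\eta G_{B(0,n)}\le\eta g_d<1$, formulas (2.8) and (2.9) give $\log\mathbb Ee^{\eta X_y}\le C_\eta h$. Hence
$$\mathbb P(X_y\ge da^2h^2-C)\le n^{-\eta da^2+o(1)}.$$
Sum over the $O(hn^{d-1})$ sites $y$ and let $\eta\uparrow1/g_d$. This proves (U) with $\gamma=d/g_d$.

### 3.2. A large capacity makes a hole when $d\ge3$

Fix $0<a<K$ and $0<\varepsilon<1/(g_d-1)$. Put $W=da^2h^2$ and $b=(1+\varepsilon)W/g_d$, so that $b(g_d-1)\le W$. We claim that
$$ah\le n-\|y\|<ah+1\quad\text{and}\quad\omega_y\ge b+\sqrt h\qquad\Longrightarrow\qquad y\notin A_n. \tag{3.2}$$

Suppose instead that $y\in A_n$, and let $\Phi=u-F+bG_D(\cdot,y)$. By (2.5) and (2.12), $\Delta\Phi=\omega-\hat\omega-b\mathbf 1_y\ge0$ on $A_n$.

Let $x\in\partial A_n$. Then $x\in\mathcal S$, $x\ne y$ and $u(x)=0$. There are two cases.

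- If $\|x-y\|<\sqrt h$, then $F(x)\ge W-Ch^{3/2}$ and $bG_D(x,y)\le b(g_d-1)\le W$.
- Otherwise, $F(x)\ge-Ch^{3/2}$ and $bG_D(x,y)\le Ch^{3/2}$.

So $\Phi\le Ch^{3/2}$ on $\partial A_n$, and the maximum principle gives $\Phi(y)\le Ch^{3/2}$. On the other hand, $G_D(y,y)\ge g_d-C/h$ by (2.2), whence $\Phi(y)\ge\varepsilon W-Ch^{3/2}$. This is a contradiction, and (3.2) follows.

There are at least $cn^{d-1}$ sites at the depth required in (3.2). Independently, each has $\omega_y\ge b+\sqrt h$ with probability $n^{-(1+\varepsilon)da^2/g_d-o(1)}$. Lemma 2.2, with $\varepsilon\downarrow0$, proves (L) with $\gamma=d/g_d$. The restriction $a<K$ is harmless because $\sqrt{g_d}<2$.

### 3.3. The case $d=2$

Let $y\in\mathcal S$ satisfy $\|y\|\le\rho(y)-s$, and take $\Lambda=B(0,\rho(y))$. By (2.5) and Lemma 2.3(a), $u-F$ is superharmonic on $\Lambda$. Using $u\ge0$, Lemma 2.3(b), and $\psi_y\le2$ on $\partial\Lambda$, we get
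$$u(y)\ge F(y)-E_yF(S(T_\Lambda))\ge2s^2-Ch^{8/5}>0.$$
Therefore
$$y\in\mathcal S\quad\text{and}\quad\|y\|\le n+H(y)-s\qquad\Longrightarrow\qquad y\in A_n. \tag{3.3}$$

## 4. Outer error

### 4.1. Tentacles are small

Here $d\ge2$. Call *tentacles* the connected components of
$$\mathcal T=\{x\in A_n\cap\mathcal S:\|x\|\ge\rho(x)+s\}.$$

**Lemma 4.1.** *Almost surely, for large $n$, we have $u\le\exp(-h^{1/7})$ on $\mathcal T\cup\partial\mathcal T$, and each tentacle has at most $M=\lceil(d+3)h^{-1/7}\log n\rceil$ sites.*

*Proof.* By (2.5) and Lemma 2.3(a), $u-F$ is subharmonic on $A_n$. Since $u=0$ on $\partial A_n$ and $\psi_y\ge0$, Lemma 2.3(b) gives, for $y\in A_n\cap\mathcal S$,
$$u(y)\le F(y)-E_yF(S(T_{A_n}))\le\psi_y(y)+Ch^{8/5}. \tag{4.1}$$

Let $A^+=\{x\in A_n\cap\mathcal S:\|x\|\ge\rho(x)\}$, and note that $\partial A^+\subset\mathcal S$. A site $x\in A_n\cap\partial A^+$ has $\|x\|<\rho(x)$ and a neighbor in $A^+$. By (2.11), $|\|x\|-\rho(x)|\le1+h^{4/5}$. So (4.1) gives
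$$u\le Ch^{8/5}\quad\text{on }\partial A^+. \tag{4.2}$$

Let $y\in A^+$ and $T=T_{A^+}$. Subharmonicity of $u-F$ and (4.2) give $E_yF(S(T))-F(y)\le Ch^{8/5}$. By Lemma 2.3(b), the same bound holds with $\psi_y$ in place of $F$. Taylor's formula shows that $\Delta\psi_y=1+O(h/n)$ on $\mathcal S$, so (2.1) yields
$$\max_{y\in A^+}E_yT\le Ch^{8/5}.$$
By the Markov property, $P_y(T>j)\le C\exp(-cjh^{-8/5})$. By Azuma's inequality, the walk travels distance $s/3$ within $j$ steps with probability at most $C\exp(-cs^2/j)$. Choosing $j=\lceil h^{7/4}\rceil$, we find
$$P_y\big(\|S(T)-y\|\ge s/3\big)\le C\exp(-ch^{3/20}). \tag{4.3}$$

Now let $x\in\mathcal T$. By (2.11), every site of $A_n$ within distance $s/2$ of $x$ lies in $A^+$. So if $y\in A_n$ and $\|y-x\|\le1$, then under $P_y$ we have $u(S(T))=0$ unless the event in (4.3) occurs. As $u$ is subharmonic on $A^+$, (4.2) and (4.3) give
$$u(y)\le Ch^{8/5}\exp(-ch^{3/20})\le\exp(-h^{1/7}).$$
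This is the first claim.

It follows that $\omega_x=\Delta u(x)\le\exp(-h^{1/7})$ for all $x\in\mathcal T$. There are at most $|\mathcal S|C^M\le n^{d+o(1)}$ connected subsets of $\mathcal S$ with $M$ sites. For each of them, the probability that all its capacities are this small is at most $n^{-d-3}$. The Borel–Cantelli lemma gives the second claim. ∎

### 4.2. The case $d=2$

Suppose $y\in A_n\cap\mathcal S$ and $\|y\|\ge\rho(y)+2s$. By (2.11), all sites of $A_n$ within distance $s/2$ of $y$ lie in $\mathcal T$. Since $A_n$ is connected and contains $0$, the tentacle of $y$ has at least $s/2$ sites. This is impossible, because $M=O(h^{6/7})=o(s)$. Thus
$$y\in\mathcal S\quad\text{and}\quad\|y\|\ge n+H(y)+2s\qquad\Longrightarrow\qquad y\notin A_n. \tag{4.4}$$

We now prove (U) and (L) for both errors, with $\gamma=\pi$. If $\delta_O(n)\ge ah$, then (4.4) gives $\max_{\mathcal S}H\ge ah-2s$. If $\delta_I(n)\ge ah$, then (3.3) gives $\max_{\mathcal S}(-H)\ge ah-s$. Since $|\mathcal S|=O(n\log n)$, Lemma 1.5(ii) proves (U).

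Conversely, let $y\in\mathcal S$. Within distance $h^2$ of $y$ there are sites $x,x'\in\mathcal S$ with
$$\|x\|=\rho(y)-2s+O(1),\qquad\|x'\|=\rho(y)+3s+O(1).$$
By (2.11), (3.3) and (4.4), we have $x\in A_n$ and $x'\notin A_n$. Hence
$$\delta_O(n)\ge\max_{\mathcal S}H-Cs,\qquad\delta_I(n)\ge\max_{\mathcal S}(-H)-Cs.$$
The first part of Lemma 1.5(iii) gives the bound on the lower limit in (L). The second part produces a site $y$, and the last display at radius $\lfloor\|y\|\rfloor$ gives the bound on the upper limit. This proves Proposition 1.1 for $d=2$.

### 4.3. Long tentacles are unlikely when $d\ge3$

Let $B=B(0,n+s)$, so that $\mathcal T=A_n\setminus B$. Suppose that $z\in A_n$ and $\|z\|\ge n+ah$, and let $V$ be the tentacle of $z$. It is adjacent to $B$, and $|V|\le M=O(h^{13/7})$. Put $q_V(x)=P_x(S(T_V)\in B)$.

The odometer is subharmonic on $V$. It vanishes on $\partial V\setminus B$, and is at most $1$ on $\partial V\cap B$ by Lemma 4.1. Hence $u\le q_V$ on $V\cup\partial V$, and
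$$\omega_x=\Delta u(x)\le E_xu(S(1))\le E_xq_V(S(1))=q_V(x)\qquad\text{for all }x\in V. \tag{4.5}$$

Let $\mathcal E_n$ be the event that $\omega\le q_V$ on some connected set $V$ which is disjoint from $B$, is adjacent to $B$, has at most $M$ sites, and reaches radius $n+ah$. For a fixed such $V$, the probability is at most $\prod_{x\in V}q_V(x)$. Lemma 1.6 with $L=\log^2h$ bounds this product by $\exp(-\kappa_da^2h^2+o(h^2))$, uniformly in $V$. There are at most $Cn^{d-1}C^M=n^{d-1+o(1)}$ choices of $V$. This proves (U) with $\gamma=\kappa_d$.

### 4.4. Small capacities make a tentacle when $d\ge3$

Fix a chain $(U_j,z_j)_{j\le J}$. Write $\lambda_j=\lambda(U_j,z_j)$ and $\zeta=\sum_jz_j$, and let $Q$ be the ratio of the chain in (1.3). Delete from each $U_j$ the sites from which the walk cannot exit $U_j$ at $0$. This leaves $\lambda_j$ unchanged, and can only improve the estimates below.

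Fix $a>0$ and let $k=\lceil ah/\|\zeta\|\rceil$. Starting at $0$, lay down $k$ translates of the first link, then $k$ of the second, and so on. The origin of each translate is placed at the marked site of the previous one. Let $V$ be the union of $\{0\}$ and these translates, which may overlap. Then
$$k\zeta\in V,\qquad |V|\le Ch,\qquad V\subset B(0,Ch).$$

Let $V'=V\setminus\{0\}$ and $q(x)=P_x(S(T_{V'})=0)$. From a site $x$ in a translate of $U_j$, the walk can reach $0$ by going down the translates one after another. So $q(x)\ge c\exp(-k(\lambda_1+\dots+\lambda_j))$, and
$$\sum_{x\in V}\log\frac1{q(x)}\le k^2\sum_{i\le j}\lambda_i|U_j|+Ck\le Qa^2h^2+Ch. \tag{4.6}$$

Consider a site $y$ with $s\le n-\|y\|<s+1$ which makes an angle at most $1/h$ with $\zeta$. Then $\|y+k\zeta\|\ge n+ah-s-2$. Let $\mathcal E_y$ be the event
$$\omega_{y+x}\le\frac{q(x)}{2g_d|V|}\ \text{ for all }x\in V,\qquad\text{and}\qquad\omega_x\le\sqrt h\ \text{ for all }x\in B(y,\sqrt h).$$
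We have $\mathbb P(\omega_0\le r)\ge r/2$ for $r\le1$, and $(1-e^{-\sqrt h})^{|B(y,\sqrt h)|}\to1$. So (4.6) gives $\mathbb P(\mathcal E_y)\ge n^{-Qa^2-o(1)}$.

We show that $\mathcal E_y$ forces $y+k\zeta\in A_n$. On this event, (2.9) and (2.10) give $X_y\le Ch^{3/2}$. Then (3.1) gives $u(y)\ge ds^2-Ch^{3/2}\ge1$. By the strong Markov property, for $x\in V'$,
$$G_{V'}(k\zeta,x)\,q(x)\le g_d\,P_{k\zeta}(S\text{ visits }x\text{ before }T_{V'})\,q(x)\le g_d\,q(k\zeta).$$
Apply (2.6) with $\Lambda=y+V'$ to get
$$u(y+k\zeta)\ge q(k\zeta)\,u(y)-\sum_{x\in V'}G_{V'}(k\zeta,x)\,\omega_{y+x}\ge\tfrac12q(k\zeta)>0.$$
Thus $y+k\zeta\in A_n$, and $\delta_O(n)\ge ah-s-2$.

There are $n^{d-1-o(1)}$ admissible sites $y$ at mutual distances at least $h^2$, and their events are independent. By Lemma 2.2, almost surely,
$$\liminf\delta_O/h\ge\sqrt{(d-1)/Q},\qquad\limsup\delta_O/h\ge\sqrt{d/Q}.$$
This holds for every chain. Comparing with (2.4) shows that $\kappa_d\ge d/K^2>0$, and $\kappa_d<\infty$ by Remark 1.3. Letting $Q\downarrow\kappa_d$ proves (L), and completes the proof of Proposition 1.1. ∎

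## Appendix A. Proof of Lemma 1.4

We prove by induction that, given the evolution up to $\sigma_k$, the unused capacities $\omega'_x$ of the unsaturated sites are independent exponential variables of mean one. This is true for $k=0$.

Let $\Lambda$ be the saturated set at time $\sigma_k$. The next saturation occurs after a time $\min_x\omega'_x/p_\Lambda(x)$. The variables $\omega'_x/p_\Lambda(x)$, for $p_\Lambda(x)>0$, are independent exponentials whose rates $p_\Lambda(x)$ sum to one. So the minimum is exponential with mean one, and it is attained at $x$ with probability $p_\Lambda(x)$, independently of its value. This is the transition rule of internal DLA. By lack of memory, given the minimum and its location, the remaining unused capacities are again independent exponentials of mean one. ∎

## Appendix B. Proof of Lemma 1.5

Let $r=\|x-y\|\ge\log\|y\|$, and let $\phi$ be the angle between $y-x$ and $y$. Then
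$$f_y(x)=\frac1{\pi r}\Big(\cos\phi-\frac r{2\|y\|}\Big)_+.$$
So $f_y(x)\le1/(\pi r)$, and $f_y$ vanishes for $r\ge2\|y\|$. Since $\int_0^{2\pi}(\cos\phi)_+^2\,d\phi=\pi/2$, comparison with an integral gives
$$\sum_{\ell\le\|x-y\|<\ell'}f_y(x)^2=\frac1{2\pi}\log\frac{\ell'}\ell+O(1)\qquad\text{for }\log\|y\|\le\ell\le\ell'\le2\|y\|. \tag{B.1}$$

**Proof of (i).** If $\|z-y\|\ge2\log^2n$, the Lipschitz dependence of (1.4) on $y$ gives $|f_x(z)-f_y(z)|\le C\log^2n/\|z-y\|^2$. For the other sites $z$, apply (B.1) to $f_x$ and $f_y$ separately. We obtain $\|f_x-f_y\|_2^2\le C\log\log n$ and $\|f_x-f_y\|_\infty\le C/\log n$. Lemma 2.1 concludes.

**Proof of (ii).** Since $\|f_y\|_\infty\to0$, formulas (2.8) and (B.1) give, for every real $\eta$,
$$\frac{\log\mathbb Ee^{\eta H(y)}}{\log\|y\|}\longrightarrow\frac{\eta^2}{4\pi}.$$
The Gärtner–Ellis theorem [7, Theorem 2.3.6] gives (ii).

**Proof of (iii).** We use the coarse-grained second moment method, as presented by Kistler [12]. Let $\nu=1$ for the first assertion and $\nu=2$ for the second, so that $\pi a^2<\nu$. Fix a small $\varepsilon>0$, and an integer $J$ such that $\theta=(1-2\varepsilon)/J<\varepsilon/20$. Set $\ell_j=n^{\varepsilon+j\theta}$ for $0\le j\le J$.

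For $n\le\|y\|\le2n$ and $1\le j\le J$, let $H_j(y)$ be the part of the sum (1.4) over $\ell_{j-1}\le\|x-y\|<\ell_j$. By (B.1) and Lemma 2.1, for all such $y$,
$$\Big|H(y)-\sum_{j=1}^JH_j(y)\Big|\le C\sqrt\varepsilon\log n, \tag{B.2}$$
where $C$ does not depend on $\varepsilon$. Put $p=n^{-\pi a^2\theta}$. As in (ii), uniformly in $y$ and $j$,
$$\mathbb P(\pm H_j(y)\ge a\theta\log n)=p\,n^{o(1)}.$$
Let $\mathcal B_y$ be the intersection of these $J$ independent events, so that $\mathbb P(\mathcal B_y)=p^Jn^{o(1)}$.

Choose a set $Y$ of diameter at most $\ell_J$, with $|Y|\ge cn^{\nu\theta J}$, which has at most $Cn^{\nu\theta j}$ points in any ball of radius $2\ell_j$. For $\nu=1$, take sites spaced about $\ell_0$ apart along an arc of $\{n\le\|y\|<n+1\}$. For $\nu=2$, take a piece of a grid of mesh $\lceil\ell_0\rceil$ inside $\{n\le\|y\|\le2n\}$. Let $Z=\sum_{y\in Y}\mathbf 1_{\mathcal B_y}$.

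Given $y,y'\in Y$, let $i\le J-1$ be the largest index with $2\ell_i\le\|y-y'\|$, and let $i=0$ if there is none. Then $\|y-y'\|<2\ell_{i+1}$. The variables $H_j(y')$ with $1\le j\le i$, and $H_j(y)$ with $j\notin\{i+1,i+2\}$, depend on pairwise disjoint sets of capacities. Hence $\mathbb P(\mathcal B_y\cap\mathcal B_{y'})\le p^{J-2+i}n^{o(1)}$. Since $n^{\nu\theta}p\ge1$,
$$\mathbb EZ^2\le|Y|\sum_{i=0}^{J-1}n^{\nu\theta(i+1)}p^{J-2+i}n^{o(1)}\le|Y|\,n^{\nu\theta J}p^{2J-3}n^{o(1)}.$$
By the Cauchy–Schwarz inequality,
$$\mathbb P(Z>0)\ge\frac{(\mathbb EZ)^2}{\mathbb EZ^2}\ge p^3n^{-o(1)}\ge n^{-\varepsilon/2}.$$

Since $\ell_J=n^{1-\varepsilon}$, we can place $cn^\varepsilon$ such sets $Y$ at mutual distances at least $2\ell_J$. Their variables $Z$ are independent, so all of them vanish with probability at most $\exp(-cn^{\varepsilon/2})$. By the Borel–Cantelli lemma and (B.2), for large $n$ some $y$ in the required region satisfies
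$$\pm H(y)\ge\big(a(1-2\varepsilon)-C\sqrt\varepsilon\big)\log n.$$
Applying this with a slightly larger $a$ and a small $\varepsilon$ proves (iii). ∎

## Appendix C. Proof of Lemma 1.6

We cut $V$ into links along level sets of $\varphi=-\log q$. This function is finite and nonnegative on $V$, and zero on $B$.

Let $m=|V|$ and $\varepsilon=1/(m+1)$. Since $\varphi$ takes at most $m$ values on $V$, for each $j\ge1$ there is $c_j\in[jL,jL+1)$ such that none of these values lies in $(c_j,c_j+\varepsilon)$. Put $c_0=-1$. The sets $V_j=\{x\in V:c_{j-1}<\varphi(x)\le c_j\}$, $j\ge1$, partition $V$.

Let $x\in V_j$. As $q$ is harmonic on $V$, we have $q(x)=E_xq(S(T_{V_j}))$. An exit site outside $B\cup V_1\cup\dots\cup V_{j-1}$ has $q\le e^{-\varepsilon}q(x)$, by the choice of $c_j$. The other exit sites therefore contribute at least $(1-e^{-\varepsilon})q(x)\ge\varepsilon q(x)/2$, and there are at most $2dm$ of them. So some $x'\in B\cup V_1\cup\dots\cup V_{j-1}$ satisfies
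$$-\log P_x(S(T_{V_j})=x')\le\varphi(x)-\varphi(x')+b. \tag{C.1}$$

Start from $z$ and iterate until $B$ is reached. Listed in reverse order, the sites obtained are $y_0\in B$ and $y_1,\dots,y_J=z$, where $y_i\in V_{j_i}$ and $j_1<\dots<j_J$. The pairs
$$(U_i,z_i)=(V_{j_i}-y_{i-1},\ y_i-y_{i-1})$$
form a chain with $\sum_iz_i=z-y_0$. Write $\lambda_i=\lambda(U_i,z_i)$.

Every $x\in V_{j_i}$ has $\varphi(x)\ge(j_i-1)L$. Summing (C.1) and using $i\le j_i$, we get, for every such $x$,
$$\lambda_1+\dots+\lambda_i\le\varphi(y_i)+ib\le j_i(L+b)+1\le\Big(1+\frac bL\Big)\varphi(x)+L+b+1.$$
Now sum over $x\in V_{j_i}$ and over $i$. The left side becomes the numerator in (1.3), which is at least $\kappa_d\|z-y_0\|^2$. The sets $V_{j_i}$ are disjoint, so the right side is at most the bound in the lemma. ∎

## Appendix D. Proof of Lemma 2.3 for $d=2$

For $x\in D\setminus\{0\}$, let $\bar x=R^2x/\|x\|^2$, and let $x^*$ be a lattice site nearest to $\bar x$. Define
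$$N(x,y)=g(y-x)-g(y-x^*)+\frac2\pi\log\frac{\|x\|}R,\qquad N(0,y)=g(y)+k_0+\frac2\pi\log R.$$
Set $\xi(y)=\sum_{x\in D}N(x,y)(\omega_x-1)$ and $F=w-\xi$. Since $\|x^*\|\ge R-1$, we have $\Delta\xi=1-\omega$ on $B(0,n+Kh)$. With (2.7), this proves (a).

Let $y\in\mathcal S$ and $k=R-\|y\|$, which is of order $h$. For $x\in D\setminus\{y\}$ put $r=\|x-y\|$ and
$$\chi=\frac{(R^2-\|x\|^2)(R^2-\|y\|^2)}{R^2r^2}\le\frac{4k(k+r)}{r^2}.$$
For $x\neq0$ we have $\|x\|^2\|y-\bar x\|^2=R^2r^2(1+\chi)$, and in particular $\|y-\bar x\|\ge r$. So (2.2) gives
$$N(x,y)=\frac1\pi\log(1+\chi)+O(1/r).$$
This also holds for $x=0$. In addition, $N(y,y)=O(\log h)$.

If $0<r<\log\|y\|$, then $f_y(x)=0$ and $|N(x,y)|\le C\log(2+h/r)$. If $r\ge\log\|y\|$, then $\chi\le Ch/r$, and
$$R^2-\|x\|^2=(\|y\|^2-\|x\|^2)_++O(nh),\qquad\frac{R^2-\|y\|^2}{R^2}=\frac{2k}{\|y\|}\big(1+O(h/n)\big).$$
In this range we therefore have $N(x,y)=4kf_y(x)+O(h^2/r^2+1/r)$. Altogether, as functions on $D$,
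$$\|N(\cdot,y)-4kf_y\|_2\le Ch,\qquad\|N(\cdot,y)-4kf_y\|_\infty\le C\log h.$$
Since $\log n=h$, Lemma 2.1 gives $\xi(y)=-4(R-\|y\|)H(y)+O(h^{3/2})$ for all $y\in\mathcal S$.

Combining this with (2.7), we get, for $x,y\in\mathcal S$,
$$(F-\psi_y)(x)=4(R-n)H(y)-2H(y)^2+4(R-\|x\|)\big(H(x)-H(y)\big)+O(h^{3/2}).$$
The first two terms do not depend on $x$. The third is $O(h^{3/2}\sqrt{\log h})$ when $\|x-y\|\le h^2$, by Lemma 1.5(i), and it is $O(h^2)$ in all cases, by (2.11). Finally, for $\Lambda$ as in (b), estimate (2.3) gives $P_y(\|S(T_\Lambda)-y\|>h^2)\le C/h$. This proves (b). ∎

## References

[1] A. Asselah and A. Gaudillière. Sublogarithmic fluctuations for internal DLA. *Ann. Probab.* 41 (2013), 1160–1179.

[2] A. Asselah and A. Gaudillière. Lower bounds on fluctuations for internal DLA. *Probab. Theory Related Fields* 158 (2014), 39–53.

[3] A. Asselah and A. Gaudillière. On outer fluctuations for internal DLA. arXiv:1904.10168.

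[4] A. Bou-Rabee and C. Panagiotis. Quantitative explosion and percolation of the divisible sandpile. arXiv:2609.02829.

[5] A. Bou-Rabee, Y. Peres and E. Sava-Huss. Divisible sandpiles via random walks in random scenery. arXiv:2604.13968.

[6] A. Bou-Rabee, V. Silvestri and A. Yadin. Gaussian fluctuations for internal DLA on cylinders. arXiv:2604.21142.

[7] A. Dembo and O. Zeitouni. *Large Deviations Techniques and Applications*, 2nd ed. Springer, 1998.

[8] T. Friedrich and L. Levine. Fast simulation of large-scale growth models. *Random Structures Algorithms* 42 (2013), 185–213.

[9] D. Jerison, L. Levine and S. Sheffield. Logarithmic fluctuations for internal DLA. *J. Amer. Math. Soc.* 25 (2012), 271–301.

[10] D. Jerison, L. Levine and S. Sheffield. Internal DLA in higher dimensions. *Electron. J. Probab.* 18 (2013), no. 98.

[11] D. Jerison, L. Levine and S. Sheffield. Internal DLA and the Gaussian free field. *Duke Math. J.* 163 (2014), 267–308.

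[12] N. Kistler. Derrida's random energy models. In *Correlated Random Systems: Five Different Methods*, Lecture Notes in Math. 2143. Springer, 2015.

[13] G. Lawler, M. Bramson and D. Griffeath. Internal diffusion limited aggregation. *Ann. Probab.* 20 (1992), 2117–2140.

[14] G. Lawler and V. Limic. *Random Walk: A Modern Introduction*. Cambridge University Press, 2010.

[15] L. Levine and Y. Peres. Strong spherical asymptotics for rotor-router aggregation and the divisible sandpile. *Potential Anal.* 30 (2009), 1–27.

[16] T. Sellke. On the asymptotic distribution of the size of a stochastic epidemic. *J. Appl. Probab.* 20 (1983), 390–394.
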